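\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\X}{\mathcal X}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Stable reduction of three point covers\\ with Galois group $\SL_2(q)$}
\author{Claude}
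\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $q$ be any power of an odd prime $p$. We determine the stable reduction at $p$ of all three point covers with Galois group $\SL_2(q)$, $\PSL_2(q)$ or $\PGL_2(q)$, in terms of an explicit equation of hypergeometric origin over a valued field of characteristic $p$. The case $q=p$ is due to Bouw and Wewers, and there the reduction of the base is a comb. For general $q$ we find tails at ordinary points, and trees of arbitrary depth whose shape is given by a closed formula.
\end{abstract}

\section*{Introduction}

A three point cover is a Galois cover of the projective line branched only at $0$, $1$ and $\infty$. Those with group $\PSL_2(q)$ or $\PGL_2(q)$, where $q=p^f$, are the analogs for triangle groups of the modular curve $X(p)$, see \cite{CV}. Bouw and Wewers \cite{BW} determine the stable reduction at $p$ of every three point cover with group $\SL_2(p)$. In the case of bad reduction the base degenerates to a comb. Its new tails sit at the roots of a hypergeometric polynomial, and each carries a Drinfeld curve. This classification is an input to the recent work of Chen \cite{Chen} on Markoff surfaces.

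The proof in \cite{BW} rests on the theory of Raynaud \cite{Ray} and Wewers \cite{Wew}, which needs a Sylow $p$-subgroup of order $p$. Obus \cite{Obus} extends parts of this theory to cyclic Sylow subgroups. Weinstein \cite{Wein} treats modular curves of any level by means of the Lubin--Tate tower. Neither method applies to a general cover with group $\SL_2(q)$, and to our knowledge the problem has remained open for every $f>1$.

\vspace{1ex}
In this paper we treat all $f$ and all odd $p$. The local monodromy of a cover $Y\to\PP^1$ defines a triple of angles $\theta$. Let $S\subset\ZZ/f$ be the set of $i$ for which $p^i\theta$ is hyperbolic (Definition \ref{hypdef}). From $\theta$ we construct matrices $B_i\in\SL_2(\bar\FF_p(x))$. Let $Y^\flat$ be the cover defined by
\[
   D_iv_i=B_i(x)\,v_{i-1}^{(p)},\qquad i\in\ZZ/f,
\]
over an extension of $\bar\FF_p((\pi))$, where $D_i=\diag(1,\pi)$ for $i\in S$ and $D_i=1$ otherwise. Our main result is that $Y$ and $Y^\flat$ have the same stable reduction away from $x=1$, up to Frobenius twists and an explicit quotient if $S=\ZZ/f$ (Theorem \ref{tiltthm}). The point $x=1$ is reached by permuting the branch points. For every cover, the equation then gives the position and the equations of all components (Theorem \ref{allthm}).

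How much of the picture of \cite{BW} survives? All of it does if $S$ has one element (Theorem \ref{combthm}). In general the hypergeometric polynomial is replaced by one polynomial $h_i$ for each $i\in S$. At a zero of exactly one of them we find $p^\nu$ Drinfeld curves. They sit at the leaves of a tree which depends only on the position of $i$ in $S$ (Theorem \ref{simplethm}), and this tree can be arbitrarily deep (Corollary \ref{deepcor}). There may also be tails where no $h_i$ vanishes (Theorem \ref{ordthm}). This happens for $\PSL_2(25)$ (Example \ref{example}).

We do not obtain a closed combinatorial formula in all cases. At common zeros of the $h_i$, at the branch points when $|S|>1$, and for components whose decomposition group is a $p$-group, our general answer is the finite procedure of Theorem \ref{allthm}. The same holds for the original component if the hypothesis of Theorem \ref{ordthm} fails. We do not treat $p=2$.

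\vspace{1ex}
The proof combines several known ideas. Rigidity produces a periodic Higgs--de Rham flow in the sense of Lan, Sheng and Zuo \cite{LSZ}, as in the work of Esnault and Groechenig \cite{EG}. The cover is recovered from it by the functor of Faltings \cite{Fal}. The $h_i$ are analogs of the partial Hasse invariants of Goren \cite{Gor}; for curves in Hilbert modular varieties see \cite{BL}. Passing to equal characteristic is an established way to bound the ramification of Fontaine--Laffaille modules \cite{Abr}. We show that it preserves the whole stable reduction. We measure ramification on generic discs, in the spirit of Abbes and Saito \cite{AS}, and the last section adapts an idea of Matignon \cite{Mat}.

The paper is arranged as follows. Section 1 collects facts on skeleta and on the Drinfeld curve. In Section 2 we construct the matrices $B_i$, and in Section 3 we compare $Y$ with $Y^\flat$. Sections 4 and 5 contain the closed formulas. In Section 6 we treat an arbitrary cover.

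\section{The skeleton of a cover}

Throughout, $p$ is an odd prime, $q=p^f$, $k=\bar\FF_p$, $e=p/(p-1)$ and $\BB=\{0,1,\infty\}$. We write $A^{(n)}$ for the matrix of $n$th powers of the entries of $A$. Curves are Berkovich curves over a complete algebraically closed field of residue characteristic $p$. The valuation is $v$, with $v(p)=1$ in characteristic zero. Covers need not be connected.

Let $Y\to\PP^1$ be a three point cover, marked at the points above $\BB$. Its {\em skeleton} is the smallest closed subgraph which contains the marked points and whose complement is a disjoint union of open discs. It is spanned by the marked points, the points of positive genus and the circles of $Y$. It is the dual graph of the stable reduction $\bar Y$, with a leg for each marked point \cite{BPR}. The component belonging to a vertex $y$ has as function field the residue field $\kappa(y)$. Its inertia group is the kernel of the action of the stabilizer of $y$ on $\kappa(y)$. The Gauss point of $\PP^1$ corresponds to the {\em original component} $\PP^1_k$ of the base.

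We describe components up to Frobenius twist, that is, we give the perfection of $\kappa(y)$. This determines the component as a scheme with group action.

Let $\xi$ be a point of the affine line, of radius $r<\infty$ in terms of $v$. Over an extension of the field $\mathcal H(\xi)$ it defines a rational point $x_0$. For $r'>r$ the disc $v(x-x_0)\geq r'$ maps to $\xi$. We call it a {\em generic disc} of $\xi$.

\begin{lem}\label{genlem}
The monodromy group of a Galois cover over a generic disc of $\xi$ is contained in the inertia group of the corresponding point above $\xi$.
\end{lem}

\begin{proof}
The field $\kappa(\xi)$ maps to the coordinate ring of the reduction of the disc, hence to its field of constants. So unramified extensions of $\mathcal H(\xi)$ split over the disc.
\end{proof}

\begin{lem}\label{zplem}
Let $z$ be a point above the Gauss point of a coordinate $t$, on a Galois cover of degree prime to $p$. Let $T$ be a $\ZZ/p$-torsor defined at $z$. Suppose that on the generic disc $t=t_0+\lambda s$ it has reduction $y^p-y=ws$ with $w\neq0$. In characteristic zero, suppose also that $v(\lambda)=e$. Then $T$ is ramified at $z$. If $T$ extends over an open disc attached to $z$ at a point $z'$ of the residue curve, then its restriction to this disc is connected, has one end, and has genus $\frac{p-1}2\ord_{z'}(w\,d\bar t)$.
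\end{lem}

\begin{proof}
The torsor is ramified by Lemma \ref{genlem}. So it has an equation $y^p-y=g/\mu$ in characteristic $p$, and $y^p=g$ or $y^p=1+\mu g$ in characteristic zero, where $v(\mu)>0$ and $d\bar g\neq0$. Restrict this equation to the generic disc. In characteristic $p$ we find that $v(\mu)=v(\lambda)$ and that $w\,d\bar t$ is a constant multiple of $d\bar g$. In characteristic zero only the first form is possible, and $w\,d\bar t$ is a constant multiple of $d\bar g/\bar g$. The claim is now the local Riemann--Hurwitz formula in degree $p$, see \cite{Saidi}, \cite{CTT}.
\end{proof}

For an $\FF_q$-torsor $T$ and $c\in\FF_q^\times$, let $T_c$ be the $\ZZ/p$-torsor obtained from the character $a\mapsto\Tr(ca)$. Over an open disc, $H^1(T,\QQ_\ell)$ is the sum of the $H^1(T_c,\QQ_\ell)$ for $c\in\FF_q^\times/\FF_p^\times$. Hence $T$ is a disjoint union of open discs if and only if every $T_c$ is. If every $T_c$ is connected with one end, then so is $T$, and the genera add up.

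The {\em Drinfeld curve} $z_1^qz_2-z_1z_2^q=1$ is a connected \'etale $\SL_2(q)$-cover of the affine $j$-line over $k$, where $z_1,z_2$ are roots of $z^{q^2}-jz^q+z$. Over a valued field of characteristic $p$, on the region $|j|>1$, the roots with $|z|<1$ form an $\FF_q$-line. Take $z_1$ in this line and put $\eta=1/z_1$, $y=-z_2/z_1$. We see that the cover is there induced from the cover
\begin{equation}\label{boreleq}
  \eta^{q-1}+\eta^{-q(q-1)}=j,\quad |\eta|>1,\qquad y^q-y=u:=\eta^{q+1},
\end{equation}
whose group is a Borel subgroup. We have $j^{q+1}=\Psi(y)$, where $\Psi=(u^{q-1}+1)^{q+1}/u^{q(q-1)}$ with $u=y^q-y$.

\begin{lem}\label{drinlem}
Let $A$ be a $2\times2$ matrix of functions in characteristic $p$, with constant determinant $\varpi^{q-1}\neq0$. Suppose that $A_{21}$ is the $(q+1)$th power of a unit. Then the $\SL_2(q)$-cover $\Phi^{(q)}=A\Phi$, $\det\Phi=\varpi$ is the pullback of the Drinfeld curve along a function $j$ with
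\begin{equation}\label{Jeq}
  j^{q+1}=J(A):=\frac{(A_{21}^{q-1}A_{11}+A_{22}^q)^{q+1}}{(A_{21}^{q-1}\det A)^q}.
\end{equation}
\end{lem}

\begin{proof}
The second row $(Z_1,Z_2)$ of $\Phi$ determines the first. Elimination gives $Z_1^qZ_2-Z_1Z_2^q=A_{21}\varpi$ and
\[
  Z_a^{q^2}-(A_{21}^{q-1}A_{11}+A_{22}^q)Z_a^q+A_{21}^{q-1}\det(A)\,Z_a=0 .
\]
Put $z_a=Z_a/(A_{21}\varpi)^{1/(q+1)}$.
\end{proof}

\section{Hypergeometric Frobenius data}

Fix an absolutely irreducible representation $\rho:\pi_1(\PP^1_{\Cp}-\BB)\to\SL_2(q)$, and let $Y\to\PP^1$ be the associated $\SL_2(q)$-cover. We do not assume that $\rho$ is surjective. Since the fundamental group is free, covers with group $\PSL_2(q)$ or $\PGL_2(q)$ lift to representations in $\SL_2(q^2)$. So they are included, on dividing by $\pm1$. In this section we attach the matrices $B_i$ to $\rho$.

Put $N=q^2-1$. For $\tau\in\BB$, take the generator of inertia which multiplies the $N$th root of a local parameter by a primitive $N$th root of unity $\zeta$. Write the eigenvalues of its image as $\bar\zeta^{\pm N\theta_\tau/2}\in k$. This defines $\theta=(\theta_\tau)\in(\frac2N\ZZ)^3$, up to signs and even integers. By \cite{Mac}, absolute irreducibility is equivalent to
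\begin{equation}\label{irreq}
   \pm\theta_0\pm\theta_1\pm\theta_\infty\notin2\ZZ,
\end{equation}
and $\rho$ is then determined by $\theta$ up to conjugation in $\GL_2(q)$. Condition \eqref{irreq} also holds for $p^i\theta$.

\begin{defn}\label{hypdef}
A triple $\theta$ is {\em hyperbolic} if there are integers $n_\tau$ with odd sum such that the numbers $\alpha_\tau=|\theta_\tau-n_\tau|$ satisfy $\sum\alpha_\tau<1$. The $n_\tau$ are then unique. We let $S\subset\ZZ/f$ be the set of $i$ such that $p^i\theta$ is hyperbolic, and write $\alpha_{i,\tau}$ for the corresponding numbers. We put $d_i=1$ for $i\in S$ and $d_i=0$ otherwise.
\end{defn}

Let $\tilde P\to\PP^1$ be the Fermat curve over $W(k)$ obtained by adjoining $x^{1/N}$ and $(1-x)^{1/N}$. An {\em orbifold bundle} is a $\mu_N^2$-equivariant vector bundle on $\tilde P_k$. We normalize degrees and orders of vanishing to agree with those on $\PP^1$, so that they lie in $\frac1N\ZZ$. Let $\Omega$ be the sheaf of differentials with logarithmic poles above $\BB$; it has degree one. An orbifold bundle has {\em type} $\theta$ if it has rank two and trivial determinant, and inertia at $\tau$ acts on the fiber with eigenvalues $\bar\zeta^{\pm N\theta_\tau/2}$.

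\begin{lem}\label{rigidlem}
Suppose that $\theta$ satisfies \eqref{irreq}.
\begin{itemize}
\item[(i)] A semistable orbifold bundle of type $\theta$ exists if and only if $\theta$ is not hyperbolic. It is then unique.
\item[(ii)] An orbifold line bundle $L$ of positive degree, with $L^{-1}\oplus L$ of type $\theta$ and with a nonzero map $\kappa:L\to L^{-1}\otimes\Omega$, exists if and only if $\theta$ is hyperbolic. The pair $(L,\kappa)$ is then unique up to isomorphism, $2\deg L=1-\sum\alpha_\tau$, and $\kappa$ has divisor $\sum\alpha_\tau[\tau]$.
\end{itemize}
\end{lem}

\begin{proof}
We may take $\theta\in[0,1]^3$. It is hyperbolic if and only if one of the four numbers
\begin{equation}\label{foureq}
   \tfrac12(\theta_\tau-\theta_{\tau'}-\theta_{\tau''}),\qquad \tfrac12(\theta_0+\theta_1+\theta_\infty)-1
\end{equation}
is positive. A bundle of type $\theta$ comes from a bundle $E$ of degree $0$ on $\PP^1_k$ with a line in each fiber above $\BB$: one multiplies a local basis adapted to the line by the powers $\mp\theta_\tau/2$ of a local parameter. A line subbundle of $E$ of degree $n$ which passes through the lines for $\tau\in I$ acquires the degree $n+\frac12\sum_{I}\theta_\tau-\frac12\sum_{\BB-I}\theta_\tau$.

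By Riemann--Roch there is a nonzero map $\mathcal O\to E$ through any one of the lines, and a nonzero map $\mathcal O(-1)\to E$ through all three. So there is no semistable bundle if a number in \eqref{foureq} is positive. If all four are negative, the degree formula shows that the bundle is semistable exactly if $E=\mathcal O^2$ and the three lines are distinct. This proves (i).

Let $L=\mathcal O(\sum l_\tau[\tau])$ be as in (ii), so that $2l_\tau\equiv\pm\theta_\tau\bmod2$. The divisor of $\kappa$ has degree $1-2\deg L<1$. Hence it has the form $\sum\alpha_\tau[\tau]$, and the numbers $n_\tau=\alpha_\tau+2l_\tau$ are integers with sum $1$. Therefore $\theta$ is hyperbolic. It determines $\alpha_\tau$ and the parity of $n_\tau$, hence $L$, and hence $\kappa$ up to a scalar. Conversely, these formulas define a pair $(L,\kappa)$ for every hyperbolic $\theta$.
\end{proof}

For $i\notin S$ let $E_i$ be the semistable bundle of type $p^i\theta$. For $i\in S$ let $(L_i,\kappa_i)$ be the pair belonging to $p^i\theta$, and put $E_i=L_i^{-1}\oplus L_i$. Let $(M_{i+1},\nabla)$ be the logarithmic inverse Cartier transform of $E_i$ (\cite{OV}, \cite{LSZ}). It has the following description, where $F$ is the absolute Frobenius.

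If $i\notin S$, it is $F^*E_i$ with its canonical connection, and we write $\varphi(\mathbf e)=F^*\mathbf e$. If $i\in S$, it is an extension of $F^*L_i$ by $F^*L_i^{-1}$. Let $\mathbf e^0,\mathbf e^1$ be dual local generators of $L_i^{-1}$ and $L_i$, and regard $\kappa_i$ as a function by means of these and $dx/x$. Away from $x=1$ the Frobenius lift $x\mapsto x^p$ gives a basis $\varphi(\mathbf e^0),\varphi(\mathbf e^1)$ with
\[
  \nabla\varphi(\mathbf e^0)=0,\qquad \nabla\varphi(\mathbf e^1)=\kappa_i^p\,\varphi(\mathbf e^0)\,dx/x .
\]
Near $x=1$ the second basis vector is $\varphi(\mathbf e^1)+\kappa_i^px^{-p}\bigl(\sum_{0<n<p}x^n/n\bigr)\varphi(\mathbf e^0)$.

\begin{prop}\label{flowprop}
If $i\notin S$ then $M_i\cong E_i$. If $i\in S$ then $M_i$ contains $L_i$ as a subbundle, and $\nabla$ induces $\kappa_i:L_i\to(M_i/L_i)\otimes\Omega$.
\end{prop}

\begin{proof}
The bundle $M_i$ has type $p^i\theta$. It has no horizontal line subbundle of positive degree. For $i-1\notin S$ this follows from Cartier descent. For $i-1\in S$ the $p$-curvature is nilpotent and nonzero, so the only horizontal line is its kernel $F^*L_{i-1}^{-1}$. If $M_i$ is unstable, Lemma \ref{rigidlem}(ii) therefore applies to the destabilizing line. Otherwise Lemma \ref{rigidlem}(i) applies.
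\end{proof}

We fix these identifications, compatibly with determinants. Away from $x=1$ each $M_i$ is a sum of two orbifold line bundles, of which we take the second to be $L_i$ if $i\in S$. Choose generators $\mathbf e_i^0,\mathbf e_i^1$ of the summands on $\PP^1_k-\BB$, of determinant one, and write them as a column $\mathbf e_i$. They also give a basis of $E_i$.

\begin{defn}\label{Bdef}
The {\em hypergeometric Frobenius datum} of $\theta$ consists of $S$ and the matrices $B_i\in\SL_2\bigl(k[x,\frac1{x(x-1)}]\bigr)$ defined by $\mathbf e_i=B_i\,\varphi(\mathbf e_{i-1})$.
\end{defn}

Since $M_i$ is given by explicit gluing, the $B_i$ are found from $\theta$ by linear algebra. Near $0$ and $\infty$ we tacitly multiply $\mathbf e_i$ by a matrix $\diag(x^l,x^{-l})$, $l\in\frac1N\ZZ$, to get a local basis. Then $B_i$ is regular there.

Put $\vartheta=x\,d/dx$ and $\nabla_\vartheta\mathbf e_i=R_i\mathbf e_i$. With $E_{ab}$ the elementary matrices, we have
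\begin{equation}\label{odeeq}
  \vartheta B_i+d_{i-1}\kappa_{i-1}^pB_iE_{21}=R_iB_i .
\end{equation}
For $i\in S$ we have $(R_i)_{21}=\kappa_i$, and hence
\begin{equation}\label{kseq}
  (\vartheta B_i\cdot B_i^{-1})_{21}=\kappa_i-d_{i-1}\kappa_{i-1}^p(B_i)_{22}^2 .
\end{equation}
For $i\in S$ let $i^-=i-n$, with $1\leq n\leq f$, be the preceding element of $S$. Put
\[
  B_{[i]}=B_iB_{i-1}^{(p)}\cdots B_{i-n+1}^{(p^{n-1})}=\begin{pmatrix}a_i&b_i\\ c_i&h_i\end{pmatrix}.
\]
The entry $h_i$ represents the composite $L_i\to M_i\to L_{i^-}^{p^n}$. We call a point of $\PP^1_k$ {\em ordinary} if none of these maps vanishes there.

\begin{lem}\label{hasselem}
The section $h_i$ is nonzero, of degree $p^n\deg L_{i^-}-\deg L_i$. Its zeros outside $\BB$ are simple, and its order at $\tau\in\BB$ is $0$ or $\alpha_{i,\tau}$. It solves the hypergeometric equation whose exponents at $\tau$, in a local basis, are $0$ and $\alpha_{i,\tau}$.
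\end{lem}

\begin{proof}
By \eqref{odeeq} the second column of $B_{[i]}$ solves $\vartheta y=R_iy$. In particular $\kappa_ib_i=\vartheta h_i-(R_i)_{22}h_i$. At a zero of $h_i$ the function $b_i$ is a unit. So $h_i\neq0$, and a zero outside $\BB$ is simple. A zero at $\tau\in\BB$ has order at most $\alpha_{i,\tau}$ and, by equivariance, congruent to $\alpha_{i,\tau}$ modulo $1$. (For $\tau=1$ use the coordinate $1-x$.) Eliminating $b_i$ gives a Fuchsian equation with singularities in $\BB$. The exponents are as stated because the residues of $\nabla$ are nilpotent and commute with inertia.
\end{proof}

\section{The equation in characteristic $p$}

In this section we replace $Y$ by a cover over the tilt $\Cp^\flat$. Choose $\pi\in\Cp^\flat$ with $\pi^\sharp=-p$. Let $\varepsilon=(1,\zeta_p,\ldots)$ and $\lambda=\varepsilon-1$. The symbol $\equiv$ means congruence modulo elements of positive valuation, unless a modulus is given. Since $(\zeta_p-1)^{p-1}/(-p)\equiv1$, we can choose compatible powers $\pi^r$, $r\in\QQ$, with $\lambda/\pi^e\equiv1$. Put
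\[
   \delta_i=\sum_{n\geq0}d_{i+n}p^{-n},\qquad \delta=\max_i\delta_i,\qquad S^*=\{i\mid\delta_i=\delta\}.
\]
Then $\delta\leq e$, with equality only if $S=\ZZ/f$. If $S\neq\emptyset$ then $S^*\subset S$. If $S\neq\ZZ/f$ and $i\in S^*$ then $i-1\notin S$, since otherwise $\delta_{i-1}=1+\delta/p>\delta$.

Let $D_i=\diag(1,\pi^{d_i})$, and consider the system
\begin{equation}\label{maineq}
   D_iv_i=B_i(x)\,v_{i-1}^{(p)},\qquad v_i=(X_i,Z_i)^t,\quad i\in\ZZ/f .
\end{equation}
Its solutions form an $\FF_q$-local system of rank two on $\PP^1_{\Cp^\flat}-\BB$, where $c$ acts on $v_i$ by $c^{p^i}$. A basis of solutions gives matrices $\Phi_i$ and $G_i=D_i\Phi_i$. Taking determinants shows that $\det G_i=c^{p^i}\pi^{\delta_i}$ for some $c\in\FF_q^\times$. We let $Y^\flat$ be the $\SL_2(q)$-cover of bases with $c=1$.

Let $\X\subset\PP^1_{\Cp}-\{0,\infty\}$ be the region $v(x-1)\leq0$, and define $\X^\flat$ over $\Cp^\flat$ in the same way. Let $\X_\infty\to\X$ be obtained by adjoining all $x^{1/p^n}$. Its Galois group $\Gamma\cong\ZZ_p$ is generated by the element $\gamma$ corresponding to $\varepsilon$. The tilt of $\X_\infty$ is the perfection of $\X^\flat$, and $\gamma(x)=\varepsilon x$ there. Tilting preserves finite \'etale covers, the underlying adic spaces and the fields $\kappa(y)$, see \cite{Sch}.

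\begin{prop}\label{faltprop}
After conjugating $\rho$ in $\GL_2(q)$, the tilt of $Y\times_{\PP^1}\X_\infty$ is the perfection of $Y^\flat|_{\X^\flat}$. The element $\gamma$ sends a solution $g_i=D_iv_i$ to a solution which is congruent modulo $\pi^p$ to
\begin{equation}\label{gammaeq}
   \gamma\bigl((1-\lambda R_i+\lambda^2R_i')\,g_i\bigr),
\end{equation}
for an integral matrix $R_i'$.
\end{prop}

\begin{proof}
By Proposition \ref{flowprop}, $M=\bigoplus M_i$ with $\mathrm{Fil}^1=\bigoplus_{i\in S}L_i$ is an equivariant logarithmic Fontaine--Faltings module on $\tilde P$. It is killed by $p$, has weights in $[0,1]\subset[0,p-2]$, and carries an action of $\FF_q$.

We use the following result of Faltings \cite[Theorems 2.3, 2.6 and 2.6$'$]{Fal}; see \cite{LYZ} for details in the logarithmic case. Such a module functorially defines an $\FF_p$-local system of the same rank on the generic fiber minus the boundary. Locally, for any logarithmic Frobenius lift, it is $\mathrm{Hom}_{\mathrm{Fil},\varphi}(M,A_{\rm cris}/p)$. For the lift $x\mapsto x^p$ the function $x$ acts on $A_{\rm cris}$ as $[x^\flat]$, and $\gamma$ acts by $h\mapsto\gamma\circ h\circ\exp(-\log[\varepsilon]\,\nabla_\vartheta)$. By descent we obtain an $\FF_q$-local system $V$ of rank two on $\PP^1_{\Cp}-\BB$.

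The maps $\varphi$ and $\varphi_1=\varphi/p$ kill $\mathrm{Fil}^p(A_{\rm cris}/p)$. So we may replace $A_{\rm cris}/p$ by its quotient $\mathcal O^{\flat+}/\pi^p$, where $\mathrm{Fil}^1=(\pi)$ and $\varphi_1(\pi a)=a^p$. A homomorphism $h$ is then a family of vectors $g_i=h(\mathbf e_i)$ with
\[
   g_i\equiv B_i(D_{i-1}^{-1}g_{i-1})^{(p)}\bmod\pi^p .
\]
The right side turns a difference of valuation $a\geq p$ into one of valuation at least $p(a-1)>a$. Hence $h$ lifts to a unique solution of \eqref{maineq}. Conversely, all solutions are integral, because $v_{i-1}^{(p)}=B_i^{-1}D_iv_i$. This identifies the tilt of $V$ and gives \eqref{gammaeq}.

It remains to show that $V\cong\rho$. In a local basis at $x=0$ the system \eqref{maineq} is \'etale on $\tilde P$. The group $\mu_N$ acts on its fiber as on the dual of the fiber of $M_0$. Passing to $\X_\infty$ does not change the prime-to-$p$ part of the local monodromy. So $V$ and $\rho$ have the same local eigenvalues at $0$. The same argument applies at $\infty$, and at $1$ with the coordinate $1-x$. The eigenvalues show that $\det V$ is trivial. Now $V\cong\rho$ by \eqref{irreq} and rigidity.
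\end{proof}

We call a point of $\X$ or $\X^\flat$ ordinary if its reduction is; this includes the Gauss point. For $S\neq\emptyset$, the {\em Igusa curve} $\mathrm{Ig}\to\PP^1_k$ is the $\FF_q^\times$-cover given by the nonzero solutions of
\begin{equation}\label{igeq}
   X_{i^-}^{p^{\,i-i^-}}=h_iX_i,\qquad i\in S .
\end{equation}
On it we define
\[
   w_i=\kappa_iX_i^2,\qquad w_c=\sum_{i\in S^*}c^{p^i}w_i,\qquad \omega_c=w_c\,\frac{dx}x\qquad(c\in\FF_q).
\]

At a rational point, the equations $v_{i-1}^{(p)}=B_i^{-1}D_iv_i$ define a finite flat scheme over the valuation ring. The points of its special fiber correspond to the solutions of \eqref{igeq}. So at a non-ordinary point all solutions of \eqref{maineq} reduce to zero. At an ordinary point those which do form a line. By \eqref{gammaeq} this line and the quotient by it descend to $\X$. Over the ordinary locus, $Y$ and $Y^\flat$ therefore consist of $q+1$ copies of an $\FF_q$-torsor over a lift of $\mathrm{Ig}$. We call these torsors $T$ and $T^\flat$.

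We say that the disc $v(x/x_0-1)\geq r$, and its Gauss point, have {\em logarithmic radius} $r$. The projection $\sharp:\X^\flat\to\X$ preserves logarithmic radii $r\leq e$, because $v(a^p-1)=p\,v(a-1)$ for $0\leq v(a-1)<1/(p-1)$.

\begin{lem}\label{disclem}
Let $x_0$ be a rational point of $\X^\flat$, over any extension of the ground field. Let $\DD^\flat$ be the disc $x=x_0(1+\lambda s)$, and let $\DD$ be its image $x=x_0^\sharp(1+(\zeta_p-1)^ps')$.
\begin{itemize}
\item[(i)] If $S\neq\ZZ/f$ or $x_0$ is not ordinary, then $Y$ splits over $\DD$ and $Y^\flat$ splits over $\DD^\flat$.
\item[(ii)] Otherwise $T_c|_\DD$ has reduction $y^p-y=w_cs'$, and $T_c^\flat|_{\DD^\flat}$ has reduction $y^p-y=(w_c-w_c^p)s$.
\item[(iii)] If $\emptyset\neq S\neq\ZZ/f$ and $x_0$ is ordinary, then $T_c^\flat$ has reduction $y^p-y=w_cs$ on the disc $x=x_0(1+\pi^\delta s)$.
\end{itemize}
Here $w_c$ is evaluated at the point of $\mathrm{Ig}$ over which the torsor is taken.
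\end{lem}

\begin{proof}
Put $x=x_0(1+\lambda's)$, with $\lambda'=\lambda$ in (i) and (ii) and $\lambda'=\pi^\delta$ in (iii). Let $\Phi_i$ and $G_i$ belong to a point of $Y^\flat$ above $x_0$, and substitute $v_i=\Phi_iu_i$. The system becomes $u_i=G_i^{-1}B_i(x)B_i(x_0)^{-1}G_i\,u_{i-1}^{(p)}$. Since $\det G_i=\pi^{\delta_i}$, its matrix is integral and congruent to
\[
   1+s\lambda'G_i^{-1}(\vartheta B_i\cdot B_i^{-1})(x_0)\,G_i .
\]
So the cover has \'etale reduction on the disc and is determined by this reduction. Let $\lambda'=\lambda$. Since $p>e$, formula \eqref{gammaeq} shows that $\gamma$ acts on the reduction by
\[
   u_i(s)\mapsto(1-\lambda G_i^{-1}R_iG_i)\,u_i(s+1).
\]

Let $Q$ be an integral matrix. Then $\lambda'G_i^{-1}QG_i\equiv0$ if $v(\lambda')>\delta_i$ or $G_i\equiv0$. In case (i) the reduced system and the action of $\gamma$ on its solutions are therefore trivial. This proves (i).

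In the other cases take the first basis vector in the distinguished line. For $i\in S^*$ we get $G_i\equiv X_iE_{12}$ and $\lambda'G_i^{-1}QG_i\equiv-Q_{21}X_i^2E_{12}$. The torsor consists of the solutions $u_i=(y_i,1)^t$, and its quotient for $c$ has the coordinate $y=\sum c^{p^i}y_i$. In case (iii), equation \eqref{kseq} gives $y_{i-1}^p-y_i=w_is$ for $i\in S^*$, and $y_{i-1}^p=y_i$ otherwise. This proves (iii).

In case (ii), equations \eqref{kseq} and \eqref{igeq} give $y_{i-1}^p-y_i=(w_i-w_{i-1}^p)s$, and $\gamma$ acts by $y_i(s)\mapsto y_i(s+1)+w_i$. So the coordinate $y'=y+w_cs$ descends to $\DD$. It satisfies $y'^p-y'=w_c^p(s^p-s)$. Finally $s'^p\equiv s^p-s$, and (ii) follows.
\end{proof}

Let $y\in Y^\flat$ lie above a point of $\X^\flat$ of logarithmic radius less than $e$. We put $U_y=1$ unless $S=\ZZ/f$ and this point is ordinary. In that case we put
\[
   U_y=\{a\in\FF_q\mid \Tr(ca)=0\text{ whenever }w_c(y)=0\text{ in }\kappa(y)\},
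\]
regarded as a subgroup of the unipotent group which acts on the copy of $T^\flat$ containing $y$.

\begin{thm}\label{tiltthm}
There is an $\SL_2(q)$-equivariant quotient map $\sharp:Y^\flat|_{\X^\flat}\to Y|_\X$ with the following properties.
\begin{itemize}
\item[(i)] Both skeleta lie above the points of logarithmic radius less than $e$.
\item[(ii)] Above these points, the fiber of $\sharp$ through $y$ is the orbit $U_y\,y$. The field $\kappa(\sharp y)$ has the same perfection as the subfield of $\kappa(y)$ fixed by the stabilizer of $y$ in $U_y$.
\end{itemize}
In particular, if $S\neq\ZZ/f$, then the stable reductions of $Y$ and $Y^\flat$ agree above $\PP^1_k-\{1\}$, equivariantly and up to Frobenius twists of the components. If $S=\ZZ/f$, they agree above every non-ordinary point other than $1$.
\end{thm}

\begin{proof}
The map is the quotient by $\Gamma$, by Proposition \ref{faltprop}. By Lemma \ref{disclem}, over a closed disc of logarithmic radius $e$ both covers are split or reduce to linear Artin--Schreier covers of the affine line. So they are disjoint unions of closed discs there. This proves (i).

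Let $y$ be as in (ii), and let $\xi\in\X$ be the point below $\sharp y$. Let $\Pi\subset\SL_2(q)\times\Gamma$ be the monodromy group of $Y\times_{\PP^1}\X_\infty$ over the generic disc $\DD$ of $\xi$ of logarithmic radius $e$. By Lemma \ref{disclem} its first projection is $U_y$. Its second projection is $\Gamma$, because $\DD^\flat$ is connected. By Lemma \ref{genlem}, $\Pi$ fixes $y$ and acts trivially on $\kappa(y)$. Hence $\Gamma y=U_y\,y$, and the stabilizers of $y$ in $\Gamma$ and in $U_y$ induce the same automorphisms of $\kappa(y)$. This proves (ii).

Where all $U_y$ are trivial, $\sharp$ is a homeomorphism which preserves the perfections of the fields $\kappa(y)$ and the branches at each point. So it identifies the skeleta, the components and the nodes.
\end{proof}

Replacing $x$ by $1-x$ gives the same result at $x=1$. We use this symmetry without further mention. If $S$ is empty, then \eqref{maineq} is defined over $k$ and $Y$ has good reduction. In the next two sections we suppose that $S\neq\emptyset$.

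\section{The reduction above the original component}

The differentials $\omega_c$ take the place of the deformation datum of \cite{BW}. We call $\tau\in\PP^1_k-\BB$ a {\em simple point} if exactly one of the $h_i$ vanishes at $\tau$.

\begin{thm}\label{ordthm}
Suppose that for $c\neq0$ the differential $\omega_c$ is nonzero on every component of $\mathrm{Ig}$.
\begin{itemize}
\item[(i)] The components of $\bar Y$ above the original component form $q+1$ copies of $\mathrm{Ig}$. Their inertia groups have order $q$.
\item[(ii)] Let $z\in\mathrm{Ig}$ lie above an ordinary point $\tau\notin\BB$. Every connected component of $Y$ above the residue class of $\tau$ has one end and genus $\frac12\sum_{c\neq0}\ord_z\omega_c$.
\item[(iii)] Further components are attached at $\tau\notin\BB$ if and only if $\tau$ is not ordinary or some $\omega_c$, $c\neq0$, vanishes above $\tau$.
\end{itemize}
The hypothesis holds if there is a simple point. It also holds if $S$ is not invariant under a nonzero translation, and then no component is attached at an ordinary point outside $\BB$.
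\end{thm}

\begin{proof}
If $S=\ZZ/f$, apply Lemma \ref{zplem} to $T_c$, using Lemma \ref{disclem}(ii). Otherwise apply it to $T_c^\flat$, using Lemma \ref{disclem}(iii) and Theorem \ref{tiltthm}. Every one of these torsors is ramified above the Gauss point, which proves (i). Adding their genera gives (ii), and (iii) for ordinary $\tau$.

Let $\tau\notin\BB$ be non-ordinary. By \eqref{igeq} and Lemma \ref{hasselem},
\begin{equation}\label{ordeq}
   \ord_\tau X_i=\frac1{q-1}\sum_{h_m(\tau)=0}p^{\langle i-m\rangle},
\end{equation}
where $\langle\cdot\rangle$ is the representative in $[0,f)$. This number lies strictly between $0$ and $1$, so $\mathrm{Ig}$ is ramified at $\tau$. The stabilizer of a connected component of $Y$ above the residue class thus contains a nontrivial element of order prime to $p$. Such an automorphism of an open disc has a rational fixed point. Since the cover is \'etale, the component is not a disc. This proves (iii).

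At a simple point the $w_i$ have distinct orders, by \eqref{ordeq}, so $w_c\neq0$. Finally, $\delta_i$ determines the sequence $(d_{i+n})_{n\geq0}$. If $S$ has no period, $S^*$ therefore has one element $i$. Then $w_c=c^{p^i}\kappa_iX_i^2$ is a unit at the ordinary points outside $\BB$.
\end{proof}

\section{The tails}

In this section we compute the reduction at a simple point $\tau$. After twisting $\rho$ by an automorphism of $\FF_q$, we may assume that $0\in S$ and $h_0(\tau)=0$. We regard $S$ as a subset of $\{0,\ldots,f-1\}$ and put
\[
   \ell_i=\sum_{0\leq n<i}d_np^{-n},\qquad \ell=\ell_f,\qquad \mu(r)=\min_{i\in S}\,(\ell_i+p^{-i}r).
\]
Define $r_0$ by $\mu(r_0)=q\ell/(q+1)$. Let $p^{-i_0},\ldots,p^{-i_m}$ be the successive slopes of $\mu$ on $[0,r_0]$. Thus $i_0=0$. Put $\nu=i_m$.

\begin{thm}\label{simplethm}
The residue class of $\tau$ contains a tree $\T$ issuing from the Gauss point, whose preimage lies in the skeleton of $Y$. At the distance given by the $a$th break of $\mu$, each branch of $\T$ splits into $p^{i_a-i_{a-1}}$ branches. The tree ends in $p^\nu$ leaves, at distance $r_0$.
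\begin{itemize}
\item[(i)] Above each leaf there is one component, the Drinfeld curve. In particular, $\rho$ is surjective.
\item[(ii)] Above the rest of $\T$ there are $q+1$ disjoint copies of it, with inertia groups of order $q$. The components above the $a$th branching are curves $\eta^{q-1}=P(s)$, with $P$ additive and separable of degree $p^{i_a-i_{a-1}}$.
\item[(iii)] There are no other components above $\tau$ if and only if $\nu\in S^*$. Any other component has a $p$-group as decomposition group.
\end{itemize}
\end{thm}

For $S=\ZZ/f$ we get a single Drinfeld curve. For $f=4$ and $S=\{0,2,3\}$ we get $p^2$ of them, each meeting $q+1$ curves of the type in (ii).

\begin{proof}
We call $i$ optimal at $r$ if it realizes the minimum $\mu(r)$. Since $\ell_i+p^{-i}\delta_i=q\ell/(q-1)$, we have $\mu(\delta)=q\ell/(q-1)$, and the optimal indices at $\delta$ are the elements of $S^*$. In particular $r_0<\delta\leq e$. If $i>0$ is optimal at some $r<e$, then $i-1\notin S$, as one sees by comparing the two terms.

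Only $\nu$ is optimal at $r_0$. To see this, extend $d_0,\ldots,d_{f-1}$ to a sequence with $\tilde d_{n+f}=-\tilde d_n$. An optimal index $i$ satisfies $r_0=\sum_{n\geq0}\tilde d_{i+n}p^{-n}$. For two such indices $i<i'$ we get $\sum_{0\leq n<f}(\tilde d_{i+n}-\tilde d_{i'+n})p^{-n}=0$. As $p>2$, all coefficients vanish, so $\tilde d$ has period $i'-i$. This contradicts $\tilde d_f=-1$.

By Theorem \ref{tiltthm} we may work with $Y^\flat$, on the perfection of the residue class. Put $t=x-\tau$, $D=\diag(1,\pi)$ and $g=Dv_0$. Then \eqref{maineq} is equivalent to
\[
   g^{(q)}=\Lambda^{(q)}B_{[0]}^{-1}g,\qquad \Lambda=D\prod_{0<i\in S}(B_{[i]}^{-1}D)^{(p^{-i})},
\]
with the factors in increasing order. The matrix $\Lambda^{(q)}$ has entries in $k[[t,\pi]]$ and determinant $\pi^{q\ell}$. Its upper left entry $a$ is a unit, because $h_i(\tau)\neq0$ for $i>0$. Its other entries are divisible by $\pi$. Put $\beta=\Lambda_{21}/\Lambda_{11}$ and $\beta'=(\Lambda_{12}/\Lambda_{11})^q$, and substitute $g=(1+\beta E_{21})g'$. We get $g'^{(q)}=Ag'$ with
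\[
   A=\diag(a,\pi^{q\ell}/a)\,Q,\qquad Q=(1+\beta'E_{12})B_{[0]}^{-1}(1+\beta E_{21}).
\]
Regard the entries of $Q$ as power series in $t,\pi,\beta$. Then $Q_{21}$ is a unit, and $Q_{11}\equiv h_0-b_0\beta\bmod\pi$. By Lemma \ref{drinlem}, $Y^\flat$ is the pullback of the Drinfeld curve along
\begin{equation}\label{jeq}
    j=H\,\pi^{-q\ell/(q+1)},
\end{equation}
where $H\in k[[t,\pi,\beta]]$ is congruent modulo $\pi$ to a unit times $h_0-b_0\beta$. Thus $H$ has no constant term, and its linear terms in $t$ and in $\beta$ are nonzero.

We claim that for any two points $t$ and $t+s$ of the residue class
\begin{equation}\label{vareq}
    H(t+s)-H(t)=\sum_{i\in S}C_i\,\pi^{\ell_i}s^{p^{-i}} .
\end{equation}
Here the $C_i$ are integral, their residues $\bar C_i$ do not depend on $t$ and $s$, and $\bar C_i\neq0$ if $i=0$ or $i-1\notin S$. Indeed, let $m_i(t,z)=(a_iz-c_i)/(h_i-b_iz)\in k[[t,z]]$ for $0<i\in S$. Put $z_i=0$ for the largest $i\in S$, and recursively $z_{i^-}=\pi\,m_i(t,z_i)^{p^{\,i^--i}}$. Then $\beta=z_0$. At the origin $\partial m_i/\partial z=h_i^{-2}\neq0$ and $\partial m_i/\partial t=-(c_i/h_i)'$. If $i-1\notin S$, the latter equals $-\kappa_i/(xh_i^2)\neq0$, by \eqref{kseq}. Taking differences along the recursion proves the claim.

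The series $H^q\in k[[t,\pi]]$ has Weierstrass degree $q$, so $H$ has zeros in the residue class. Let $\T$ be the union of the paths from the Gauss point to these zeros, cut off at distance $r_0$. Apply \eqref{vareq} with $t$ a zero. At a point $\xi\in\T$ at rational distance $r$ we get $v(H)=\mu(r)$. In a coordinate $s_\xi$ on the corresponding disc, $H/\pi^{\mu(r)}$ has reduction
\[
   \bar H=\sum_{i\text{ optimal at }r}\bar C_i\,s_\xi^{p^{-i}} .
\]
Counting the roots of $\bar H$ gives the shape of $\T$. At a leaf, $j$ is integral with reduction $\bar C_\nu s_\xi^{p^{-\nu}}$. This proves (i), and shows that the cover splits over the open discs beyond the leaf.

Now let $0<r<r_0$. Then $|j|>1$ and \eqref{boreleq} applies. The first equation reduces to $\eta^{q-1}=\bar H$. This curve is irreducible, and at a branching it has the form stated in (ii). Define $r'$ by
\[
    \mu(r')=\frac{q\ell-2\mu(r)}{q-1}=-v(u/H).
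\]
As $r$ runs through $(0,r_0)$, the number $r'$ runs through $(r_0,\delta)$. Let $\bar u$ be the reduction of $\pi^{\mu(r')}u/H$, so that $\bar u^{q-1}=\bar H^2$.

Consider the generic disc $t=t_1+\pi^{r'}s$ of $\xi$. On it the variation $\Delta H$ has valuation $\mu(r')>\mu(r)$. Since $(q+1)/(q-1)=-1$ in $k$, we get $\Delta u\equiv-(u/H)\Delta H$. By \eqref{vareq} the torsor $y^p-y=cu$ therefore has reduction isomorphic to
\[
    y^p-y=-ws,\qquad w=\sum_{i\text{ optimal at }r'}(c\,\bar C_i\bar u)^{p^i}.
\]
As $\bar u$ is not constant, $w\neq0$. By Lemma \ref{zplem} the inertia group has order $q$. This proves (ii). Each copy of $\T$ joins points of positive genus to the fiber of the Gauss point, so it lies in the skeleton.

The directions at $\xi$ which leave $\T$ are those where $\bar H\neq0,\infty$. Over such an open disc the cover is induced from an $\FF_q$-torsor. By Lemma \ref{zplem} it is a union of discs if and only if no $w$ vanishes there. This holds in all these directions if one index is optimal at $r'$. It fails in some direction if several are, since then $w$, as a polynomial in $\bar u$, has a nonzero root. So there are no other components if and only if $\mu$ has no break in $(r_0,\delta)$. This means that $\nu$ is optimal at $\delta$, which proves (iii).
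\end{proof}

\begin{cor}\label{deepcor}
Let $p\geq5$. For every $m\geq2$ there is a three point cover with group $\SL_2(q)$, for some power $q$ of $p$, for which the tree $\T$ has $m-1$ successive levels of branching.
\end{cor}

\begin{proof}
Consider the self-map of $[0,1]^3$ which sends each coordinate $a$ to the distance from $pa$ to $2\ZZ$. It maps each of the cubes $K_1=[1-\frac1p,1]^3$ and $K_0=[\frac{p-1}{2p},\frac{p+1}{2p}]^3$ onto $[0,1]^3$, with contracting inverse. So for any $S\subset\ZZ/f$ there is a point $\theta$ fixed by the $f$th iterate whose $i$th iterate lies in $K_{d_i}$. Points of $K_1$ are hyperbolic with $\deg L\geq1/5$. For points of $K_0$ the numbers \eqref{foureq} are negative. In both cases \eqref{irreq} holds. Since $q\theta_\tau\equiv\pm\theta_\tau\bmod2$, the three traces lie in $\FF_q$. By \cite{Mac} they come from a representation $\rho$. Thus every set $S$ occurs.

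Let $S$ contain $0$ and have successive gaps $m,m-1,\ldots,1,n$, with $n$ large. By Lemma \ref{hasselem}, $h_0$ has at least $p^n/5-3/2$ zeros outside $\BB$, while the degrees of the other $h_i$ are bounded independently of $n$. So some zero of $h_0$ is a simple point. Two consecutive terms of $\mu$, with gap $b$, cross at $r=1/(1-p^{-b})$. These values increase as the gaps decrease. At the crossing with $b=2$ the value of $\mu$ is less than $\ell$, and neither number depends on $n$. For large $n$ this crossing therefore occurs before $r_0$.
\end{proof}

The next theorem extends the description of \cite{BW} to all $q$, when $S$ has one element.

\begin{thm}\label{combthm}
Suppose that $S=\{0\}$ and $f\geq2$. For $\tau\in\BB$ put $m_\tau=(q-1)\alpha_{0,\tau}$ if the local monodromy has eigenvalues in $\FF_q$, and $m_\tau=(q+1)\alpha_{0,\tau}$ otherwise. The base of the stable reduction is a comb.
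\begin{itemize}
\item[(i)] Above the original component there are $q+1$ copies of $X^{q-1}=h_0$.
\item[(ii)] There are $(q-1-m_0-m_1-m_\infty)/2$ new tails, at the zeros of $h_0$ outside $\BB$. Each carries the Drinfeld curve.
\item[(iii)] There is one tail at each $\tau\in\BB$. The associated $\PGL_2(q)$-cover of this tail is $(y^q-y)^{q-1}=s^{m_\tau}$ in the first case and $\Psi(y)=s^{m_\tau}$ in the second.
\end{itemize}
\end{thm}

\begin{proof}
Outside $\BB$ the description follows from Theorems \ref{ordthm} and \ref{simplethm}. A triple which satisfies \eqref{irreq} and has an integral entry is hyperbolic. Since $S\neq\ZZ/f$, no $\alpha_{0,\tau}$ is zero.

It suffices to treat $\tau=0$. Write $\alpha=\alpha_{0,0}$ and $m=m_0$, and let $a,b,c,h$ be the entries of $B_{[0]}$ in a local basis. The system is $v_0^{(q)}=Av_0$ with
\[
   A=\begin{pmatrix}h&-b\pi\\ -c&a\pi\end{pmatrix}.
\]
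Since $-1\notin S$, equation \eqref{kseq} gives $h\,\vartheta c-c\,\vartheta h=\kappa_0$. By equivariance $\ord(hc)\equiv\alpha\bmod1$. So one of $h,c$ is a unit, the other has order $\alpha$, and $N\alpha$ is prime to $p$. Compare the actions of inertia on the fibers. If $h$ is a unit, the local eigenvalues have order dividing $q-1$. If $c$ is a unit, they have order dividing $q+1$. These are the two cases of the theorem. The count in (ii) now follows from Lemma \ref{hasselem}.

Suppose that $c$ is a unit. Then $\ord a\geq1-\alpha$, since $ah$ is invariant. Also $q(1-\alpha)\geq\alpha$, since $m\leq q$. So $c^{q-1}h+a^q\pi^q$ is $x^\alpha$ times a unit, and $J(A)$ is $x^m/\pi^q$ times a unit of $k[[x,\pi]]$. The $\PGL_2(q)$-cover is $\Psi(y)=J(A)$.

Suppose that $h$ is a unit. The equation $A_{11}\beta=\beta^q(A_{21}\beta+A_{22})-A_{12}$ has a unique solution $\beta\in\pi k[[x^{1/N},\pi]]$, by iteration. Replacing $X_0$ by $X_0-\beta Z_0$ makes $A$ lower triangular, with the same entry $A_{21}$ and with diagonal $(a',\pi/a')$ for a unit $a'$. The $\PGL_2(q)$-cover is then $(y^q-y)^{q-1}=c^{q-1}a'^{q+1}/\pi^q$. Again the right side is $x^m/\pi^q$ times a unit.

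Since $m$ is prime to $p$, the right side equals $s^m$ for a coordinate $s$ on the residue class, in both cases. So the cover is the restriction of a cover of the $s$-line which is defined over $k$ and branched only at $0$ and $\infty$. Its vertices lie above the Gauss point of $s$. Passing to $\SL_2(q)$ is a tame double cover, which adds no vertices. Now apply Theorem \ref{tiltthm}.
\end{proof}

\begin{exa}\label{example}
Let $q=25$ and $\theta=(1,0,\frac1{12})$. Then $Y/\{\pm1\}$ is a $\PSL_2(25)$-cover with ramification $(5,5,12)$ and genus $2016$. We have $S=\ZZ/2$, with angles $(0,0,\frac1{12})$ and $(0,0,\frac5{12})$. By Lemma \ref{hasselem}, the sections $h_0$ and $h_1$ are given by the polynomials
\[
   P_0=1-2x,\qquad P_1=1+4x+x^2 .
\]
So there are three simple points, each with one Drinfeld curve. By \eqref{igeq}, $(w_1/w_0)^6$ is a constant times $(P_0/P_1)^2$. The constant is $1$, because \eqref{kseq} gives $w_i=w_{i-1}^5$ at $x=0$. At an ordinary point outside $\BB$, some $\omega_c$ vanishes if and only if $(w_1/w_0)^6=1$. We have
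\[
   P_1^2-P_0^2=x(x-1)(x-2)(x-4).
\]
By Theorem \ref{ordthm} there are tails at the ordinary points $x=2$ and $x=4$. Each connected component above them has genus $2$.

We check this against the genus. Modulo $\pm1$ there are $26$ Igusa curves of genus $11$, three Drinfeld curves of genus $144$, and $2\cdot312$ curves of genus $2$. They span a graph with first Betti number $50$. Indeed $286+432+1248+50=2016$.
\end{exa}

\section{Three point covers with Galois group $\SL_2(q)$}

In this section $\rho$ is arbitrary. We show how to read off all components from \eqref{maineq}. Eliminating $v_1,\ldots,v_{f-1}$ gives $v_0^{(q)}=Av_0$, with
\[
   A=(B_1^{-1}D_1)^{(p^{f-1})}(B_2^{-1}D_2)^{(p^{f-2})}\cdots(B_f^{-1}D_f).
\]
After a constant unimodular change of $v_0$ we may assume that $A_{21}\neq0$. Let $(Z_1,Z_2)$ be the second row of $\Phi_0$. Put $y=-Z_2/Z_1$ and $u=y^q-y$. These are rational functions on $Y^\flat$, and $\Psi(y)=J(A)$.

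Write $\partial^{[m]}$ for the $m$th Hasse derivative with respect to $x$. Let $\Sigma_n\subset\X^\flat$ be the finite set formed by the isolated zeros of $A_{21}$ and of $A_{21}^{q-1}A_{11}+A_{22}^q$, together with the images of the isolated zeros of the functions
\begin{equation}\label{locateeq}
   \sum_{a=0}^n\bigl(\partial^{[p^a]}(cu)\bigr)^{p^{n-a}},\qquad c\in\FF_q^\times .
\end{equation}
These are analogs of the polynomial used by Matignon \cite{Mat} for $p$-cyclic covers. Let $\T_n$ be the convex hull of $\Sigma_n\cup\{0,\infty\}$.

\begin{thm}\label{allthm}
Let $p$ be odd, and let $Y\to\PP^1_{\Cp}$ be the three point cover attached to an absolutely irreducible representation in $\SL_2(q)$. For all large $n$, its stable reduction above $\PP^1_k-\{1\}$ is obtained as follows.
\begin{itemize}
\item[(a)] The skeleton of $Y$ lies above the image under $\sharp$ of the part of $\T_n$ of logarithmic radius less than $p/(p-1)$.
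\item[(b)] Let $\xi$ be a point of type $2$ in this part, and adjoin $A_{21}^{1/(q+1)}$. If $|J(A)|\leq1$ at $\xi$, the inertia groups of $Y^\flat$ above $\xi$ are trivial, and the residue curves are given by
\[
   z_1^qz_2-z_1z_2^q=1,\qquad z_1^{q^2}z_2-z_1z_2^{q^2}=\bar\jmath .
\]
Otherwise they form $q+1$ copies of the reduction of the Kummer and Artin--Schreier equations \eqref{boreleq}.
\item[(c)] The points and residue curves of $Y$ are the quotients of those of $Y^\flat$ by the groups $U_y$. These groups are trivial unless $S=\ZZ/f$ and $\xi$ is ordinary.
\end{itemize}
The part above $x=1$ is obtained by exchanging $0$ and $1$.
\end{thm}

A value of $n$ is large enough once the genera and the circles found above $\T_n$, in the two coordinates, account for the genus of $Y$.

\begin{proof}
Part (b) is Lemma \ref{drinlem}, and (c) is Theorem \ref{tiltthm}. A quotient of an open disc by a finite group is an open disc. For (a) it therefore suffices to show that $Y^\flat$ is a disjoint union of open discs above each connected component $\DD$ of $\X^\flat-\T_n$.

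On the open disc $\DD$ the function $A_{21}$ is a unit, so it has a $(q+1)$th root. Moreover $|j|$ is constant. If $|j|\leq1$, then $j(\DD)$ lies in one residue class and the cover splits. Otherwise the cover is induced from the torsor $y^q-y=u$, for a branch of $u$ which is analytic on $\DD$. Suppose that it is not a union of discs. Then the same holds for some torsor $y^p-y=cu$.

Let $\EE\subset\DD$ be the closed disc belonging to an end point of the image of the skeleton of this torsor, and let $s$ be a linear coordinate on $\EE$. Only finitely many coefficients of the series $cu$ in $s$ have valuation at most $0$. Hence
\[
    cu=\text{constant}+g+b^p-b+u^+,
\]
where $g$ and $b$ are polynomials, all exponents in $g$ are prime to $p$, and $u^+\equiv0$. Suppose that $g$ is not integral, or that $\deg\bar g\leq1$. Then each point of the torsor above the Gauss point of $\EE$ has genus $0$ and only one branch leaving $\EE$. Such a point cannot be an end of the skeleton. So $g$ is integral and $m=\deg\bar g\geq2$.

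In particular $Y^\flat$ has a point of positive genus above the Gauss point of $\EE$. Therefore the pairs $(\EE,cu)$ which can occur belong to a finite set independent of $n$. It remains to show that each such $\EE$ meets $\Sigma_n$ for large $n$, since this contradicts $\EE\subset\DD$.

Consider the additive operator $\mathcal L(\psi)=\sum_{a=0}^n(\partial_s^{[p^a]}\psi)^{p^{-a}}$. The function \eqref{locateeq} is a constant multiple of $\mathcal L(cu)^{p^n}$. The sum telescopes for $b^p-b$:
\[
   \mathcal L(b^p-b)=-(\partial_s^{[p^n]}b)^{p^{-n}},
\]
and this is zero if $p^n>\deg b$. Then $\mathcal L(cu)^{p^n}$ is integral on $\EE$ with reduction $\mathcal L(\bar g)^{p^n}$. This polynomial has degree $(m-1)p^n>0$, its leading term coming from $a=0$. So \eqref{locateeq} has an isolated zero in $\EE$. This proves the theorem.
\end{proof}

\end{document}
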